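\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\N{{\mathbb N}}\def\T{{\mathbb T}}
\def\P{{\mathbb P}}\def\E{{\mathbb E}}\def\bP{{\mathbf P}}\def\bE{{\mathbf E}}
\def\cA{{\mathcal A}}\def\cD{{\mathcal D}}\def\cG{{\mathcal G}}
\def\cp{\mathrm{cap}\,}\def\Tr{\mathrm{Tr}\,}\def\Loc{\mathrm{Loc}}
\def\eps{\epsilon}\def\vp{\varphi}

\begin{document}
\title{Anderson localisation and Poisson statistics\\
for regions with a Brownian boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet Laplacian on the three-dimensional unit torus cut by a
Brownian path of time length $s\to\infty$. The cut torus is connected and has
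full volume. We prove that nevertheless (i) its lowest $cs^3$ eigenfunctions
are exponentially localised at a rate of order $s$, and (ii) at almost every
energy in this range the rescaled eigenvalues and localisation centres converge
to a Poisson process. For the limiting operator, the Dirichlet Laplacian outside
Brownian interlacements in $\R^3$, we prove that at low energy the spectrum is
pure point and simple, the dynamics is localised, and the density of states is
smooth and positive.

\medskip\noindent
{\it AMS} 2020 {\it subject classifications.} 35P20, 47B80, 60J65, 82B44.\\
{\it Key words and phrases.} Laplacian, Brownian motion, Brownian
interlacements, Anderson localisation, density of states, eigenvalue statistics.
\end{abstract}

\section{Introduction and main results}

A Brownian path in three dimensions has zero volume but positive capacity, and
so it is felt by the Laplacian. Van den Berg, Bolthausen and den Hollander
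\cite{BBH1} considered the region left when such a path, of time length $s$, is
removed from the unit torus $\T^3$. They found the asymptotics of its expected
inradius and raised the problem of its spectrum, conjecturing that the first
eigenvalue behaves like that of the largest inscribed ball. Later work treats
the largest holes \cite{GdH} and the torsional rigidity \cite{BBH2}. These
quantities reflect either the very bottom of the spectrum or an average over it.
Here we describe the individual eigenfunctions and eigenvalues in a range that
contains of order $s^3$ of them. Sections \ref{S1.1}--\ref{S1.3} state the
results, Section \ref{S1.4} discusses them, and Sections \ref{S2}--\ref{S6}
contain the proofs.

\subsection{Eigenfunctions of a torus cut by a Brownian path}\label{S1.1}

Let $\beta$ be Brownian motion on $\T^3$ with generator $\Delta$, started at
$0$, with law $\P$. Let $\lambda_{1,s}\le\lambda_{2,s}\le\cdots$ be the
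Dirichlet eigenvalues of $\T^3\setminus\beta[0,s]$, and let $(\vp_{j,s})$ be any
corresponding real orthonormal basis. A \emph{centre} of a function $\vp$ is a
point $x$ with $|\vp(x)|\ge\frac12\sup|\vp|$. Let $x_{j,s}$ be a centre of
$\vp_{j,s}$. The region $\T^3\setminus\beta[0,s]$ is connected, and its typical
holes have size $1/s$ \cite{GdH}. Hence the natural unit of energy is $s^2$.
The same constant $E_0>0$ appears in all four theorems.

\begin{theorem}\label{T1}
There exist $E_0,c,A>0$ such that, with probability tending to $1$ as
$s\to\infty$, for all $j$ with $\lambda_{j,s}\le E_0s^2$,
\[
|\vp_{j,s}(x)|\le \exp\big(-c\,s\,d(x,x_{j,s})\big)
\qquad\text{whenever}\qquad d(x,x_{j,s})\ge (\log s)^A/s .
\]
\end{theorem}

\subsection{Eigenvalue statistics}\label{S1.2}

\begin{theorem}\label{T2}
\textup{(a)} There is a non-random non-decreasing function $N$ such that, at
each of its continuity points,
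\[
\lim_{s\to\infty}s^{-3}\,\#\{j\colon\lambda_{j,s}\le Es^2\}=N(E)
\quad\text{in probability.}
\]
\textup{(b)} On $(0,E_0)$ the function $N$ is infinitely differentiable, and
$N'(E)\ge 3N(E)/(2E)>0$.
\end{theorem}

Thus the mean spacing of the eigenvalues near $Es^2$ is $1/(sN'(E))$. The next
theorem identifies the spectrum on this scale.

\begin{theorem}\label{T3}
For Lebesgue almost every $E\in(0,E_0)$, the point process
\[
\Xi_s=\sum_j\delta_{(s(\lambda_{j,s}-Es^2),\,x_{j,s})}
\]
converges in distribution as $s\to\infty$ to the Poisson process on
$\R\times\T^3$ with constant intensity $N'(E)$.
\end{theorem}

\subsection{The Laplacian outside Brownian interlacements}\label{S1.3}

Brownian interlacements at level $u$ form a translation invariant Poisson cloud
of labelled, doubly infinite Brownian trajectories in $\R^3$ \cite{Sz2}. Write
$\bP_u$ for its law and $K$ for the union of the trajectories. In a ball of
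radius $\ell$, $K$ is the trace of a Poisson number, with mean $4\pi u\ell$, of
independent Brownian motions started uniformly on the boundary of the ball. For
compact $F$ we have $\bP_u(K\cap F=\emptyset)=e^{-u\,\cp F}$. Let $H\ge0$ be the
Dirichlet Laplacian of $\R^3\setminus K$, acting in $L^2(\R^3)$. Since $uK$
under $\bP_u$ has the law of $K$ under $\bP_1$, it suffices to consider $u=1$.

\begin{theorem}\label{T4}
\textup{(a)} $\bP_1$-a.s., the spectrum of $H$ is $[0,\infty)$, and in $[0,E_0]$
it is pure point with exponentially decaying eigenfunctions.\\
\textup{(b)} There exist $C,\zeta>0$ such that, for all $x,y\in\R^3$,
\[
\bE_1\Big(\sup_{t\in\R}\big\|1_{B(x,1)}\,e^{-itH}1_{[0,E_0]}(H)\,1_{B(y,1)}\big\|\Big)
\le C\exp(-|x-y|^\zeta).
\]
\textup{(c)} $\bP_1$-a.s., all eigenvalues in $[0,E_0]$ are simple.
\end{theorem}

The function $N$ in Theorem \ref{T2} is the integrated density of states of $H$.

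\subsection{Discussion and open problems}\label{S1.4}

{\bf Localisation.} The question is specific to dimension three. In dimension
two the path cuts the torus into small components, and in dimensions four and
higher it is polar. We know of no earlier localisation theorem for an operator
whose disorder is a Brownian path or an interlacement. The closest results
concern Bernoulli and Poisson potentials \cite{BK,GHK}. They use independence at
a distance and quantitative unique continuation. Here the correlations decay
only like $1/|x|$, and unique continuation estimates for bounded potentials do
not apply to a Dirichlet condition on a fractal.

We use the multiscale scheme of Fr\"ohlich and Spencer \cite{FS} and von Dreifus
and Klein \cite{DK}, with a radial iteration as in \cite{Ch}. Both probabilistic
inputs of the scheme come from one observation: in a ball, the radius and the
level affect $K$ only through a dilation and through the number of paths.
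Varying the radius gives a Wegner estimate (compare \cite{Ti} for Poisson
potentials). Varying the level gives a decoupling inequality. This is a form of
Sznitman's sprinkling \cite{Sz1} that applies to non-monotone events, at the
price of a polynomial factor. The excursion decomposition is of the type used in
\cite{DPR,GdH}.

\medskip\noindent
{\bf Poisson statistics.} Poisson statistics were obtained by Molchanov
\cite{Mo} in dimension one and by Minami \cite{Mi} on the lattice; see \cite{GK}
for the joint law with the centres. For continuum alloy-type potentials with
regular couplings they are due to Dietlein and Elgart \cite{DE}, who split
clusters of eigenvalues by varying the couplings analytically. Our model has no
couplings to vary. We resample a small piece of the path, at a place selected by
the eigenfunctions, so as to produce a perturbation that is nearly of rank one.
(Rank one perturbations also give simplicity in the Anderson model \cite{Si}.)
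This proves Theorem \ref{T4}(c), which together with Lebesgue's differentiation
theorem takes the place of Minami's estimate.

\medskip\noindent
{\bf Open problems.} Our $E_0$ is small and not explicit. We expect a transition
to extended eigenfunctions at a finite multiple of $s^2$, and we expect Theorem
\ref{T3} to hold for every $E\in(0,E_0)$. We prove neither. Nor do we address
the constant in the conjecture of \cite{BBH1} on $\lambda_{1,s}$.

\section{Preparations}\label{S2}

From now on we multiply all lengths on the torus by $s$. The torus becomes
$\T_s=\R^3/s\Z^3$, the obstacle becomes a Brownian path $K$ of time length
$s^3$, and the eigenvalues become $\lambda_{j,s}/s^2$. Balls $B(x,r)$ are open,
$B_r=B(0,r)$, and $[E\pm\eps]=[E-\eps,E+\eps]$. Constants $c,C>0$ may change
from line to line. Events defined by the existence of an energy or of a solution
are projections of Borel sets, and we work with completed measures.

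\subsection{Solutions and resonances}

For $D$ open in $\R^3$ or $\T_s$, let $H_D\ge0$ be the Dirichlet Laplacian of
$D\setminus K$, and write $H$ when $D$ is the whole space. Functions in its
domain are continuous on $D\setminus K$ and are set to $0$ elsewhere. Domination
by the free heat kernel gives, for orthonormal eigenfunctions,
\begin{equation}\label{weyl}
\sum_{\lambda_i\le E}\vp_i(x)^2\le C(1+E)^{3/2},
\end{equation}
and the same bound for the diagonal of the kernel of $1_{[0,E]}(H_D)$.

An \emph{$E$-solution in $D$} is a real function $\psi$ such that
$-\Delta\psi=E\psi$ in $D\setminus K$ and $\chi\psi\in\mathrm{Dom}(H)$ for all
$\chi\in C_c^\infty(D)$. This notion depends on $K\cap D$ only. By Kato's
inequality, $\Delta|\psi|\ge-E|\psi|$ in all of $D$, so $|\psi|$ satisfies a
mean value inequality with constants independent of $K$. A \emph{cutoff} is a
smooth $[0,1]$-valued function with first and second derivatives bounded by $C$.
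If $\chi\in C_c^\infty(D)$ is a cutoff, $E\in[0,1]$, and the $1$-neighbourhood
$U$ of the support of $\nabla\chi$ lies in $D$, then Caccioppoli's inequality
gives
\begin{equation}\label{cut}
\|(H-E)\chi\psi\|\le C\|\psi\|_{L^2(U)}.
\end{equation}

For $I=[E\pm\eps]$, let $q(D,I)$ be the largest dimension of a space of functions
$f\in\mathrm{Dom}(H)$, compactly supported in $D$, on which
$\|(H-E)f\|\le\eps\|f\|$. This number depends on $K\cap D$ only, increases with
$D$, is superadditive over disjoint sets, and satisfies
\begin{equation}\label{qtr}
q(D,I)\le\Tr 1_I(H_{D'}),\qquad D\subset D'.
\end{equation}
Call $D$ \emph{$(E,\eps)$-resonant} if $q(D,[E\pm\eps])\ge1$. If $r\ge5$ and
$B(x,r)$ is not $(E,\eps)$-resonant, then by \eqref{cut} and the mean value
inequality every $E$-solution in it satisfies
\begin{equation}\label{nr}
\sup_{B(x,r-4)}|\psi|\le Cr\eps^{-1}\sup_{B(x,r)\setminus B(x,r-4)}|\psi|.
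\end{equation}

Let $\nu^n_\ell$ be the law of the trace in $B_\ell$ of $n$ independent Brownian
motions started uniformly on $\partial B_\ell$, and let $p_n(a)=e^{-a}a^n/n!$.
In $B_\ell$ we have
\begin{equation}\label{mix}
\bP_u=\sum_np_n(4\pi u\ell)\,\nu_\ell^n .
\end{equation}
To deal with the ends of the path on the torus, let $\bP_u^*$ be the law
obtained by adding to $K$ an independent Brownian path started at the origin.

\begin{lemma}\label{L1}
Let $L\ge1$, $u\in[0,8]$, $E\in[0,2]$ and $\eps>0$. Under $\bP_u$ or $\bP_u^*$,
the ball $B_L$ is $(E,\eps)$-resonant with probability at most $CL^7\eps$. For
two independent configurations with such laws, the probability that $B_L$ is
$(E,\eps)$-resonant in both for a common $E\in[0,1]$ is at most $CL^{10}\eps$.
\end{lemma}

\begin{proof}
We may assume that $\eps\le1$. By \eqref{qtr}, resonance implies that
$H_{B_\rho}$ has an eigenvalue in $[E\pm\eps]$ for every $\rho\in[L,L+1]$. By
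Brownian scaling, the eigenvalues of $H_{B_\rho}$ under $\nu_\rho^n$ have the
law of $(\lambda_i/\rho^2)$, where $\lambda_i\ge\pi^2$ are those of $H_{B_1}$
under $\nu_1^n$. The same holds with the extra path. At most $CL^3$ of the
functions $\rho\mapsto\lambda_i/\rho^2$ meet $[E\pm\eps]$, and each does so on a
set of length at most $CL^3\eps$. Integrate \eqref{mix} over $\rho\in[L,L+1]$
and use that $\sum_n\sup_\rho p_n(4\pi u\rho)\le CL$, to get the first claim.

In the second claim, the second configuration is $(\lambda,2\eps)$-resonant for
one of the at most $CL^3$ eigenvalues $\lambda\le2$ of the operator $H_{B_L}$ of
the first configuration.
\end{proof}

\subsection{Excursions}

Let $\ell$ be large, let $R\ge\ell^3$, and let $x_1,\dots,x_k$ have mutual
distances at least $2R$. An \emph{excursion at $x_i$} is a piece of a path that
begins when the path first reaches $\bar B(x_i,R/2)$ after having been outside
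$B(x_i,R)$, ends when it next leaves $B(x_i,R)$, and meets $B(x_i,\ell)$ in
between. Its \emph{trace} is its intersection with $B(x_i,\ell)$, translated by
$-x_i$. Let $\cG$ be generated by the pieces that remain when the excursions are
deleted, listed in order, each with its own clock. Let $\nu_{\ell,R}^n$ be
defined like $\nu_\ell^n$, with the motions stopped on leaving $B_R$. The next
lemma applies to interlacements, and to finitely many independent Brownian
motions run forever on $\T_s$ when $R<s/2$.

\begin{lemma}\label{L2}
Given $\cG$, the traces of the excursions are independent, and each has density
$1+O(\ell/R)$ with respect to $\nu^1_{\ell,R}$. For $n\le32\pi\ell$, both
$\nu_{\ell,R}^n$ and the conditional law of the union of $n$ specified traces at
$x_i$ are bounded by the measure $\ell\,\bP_{n/(4\pi\ell)}$ on configurations in
$B_\ell$.
\end{lemma}

\begin{proof}
By the strong Markov property the excursions are conditionally independent
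Brownian motions, each conditioned on its exit point and on meeting the small
ball. Expand the Poisson kernel of the annulus $\ell<|x|<R$ on the inner sphere
in spherical harmonics. The radial factor of degree $m$ is
\[
(\ell/|x|)^{m+1}\,\frac{1-(|x|/R)^{2m+1}}{1-(\ell/R)^{2m+1}},
\]
and for $R/2\le|x|<R$ this is at most $(2m+1)(2\ell/R)^m$ times the factor of
degree $0$. Hence the entrance point into the small ball has density
$1+O(\ell/R)$ with respect to the uniform law. Letting $|x|\uparrow R$ and
reversing time, we get the same for the exit point from the large ball, given
the path up to its last visit to the small ball. This proves the first claim.

A motion that has left $B_R$ never returns to $B_\ell$ with probability
$1-\ell/R$, so that $\nu_{\ell,R}^n\le(1-\ell/R)^{-n}\nu_\ell^n$. Moreover,
$\nu_\ell^n\le p_n(n)^{-1}\bP_{n/(4\pi\ell)}$ by \eqref{mix}. Since
$n\ell/R\le C/\ell$ and $p_n(n)^{-1}\le C\ell^{1/2}$, the second claim follows.
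\end{proof}

Under $\bP_u$, the number $n_x$ of excursions at $x$ is a sum of a Poisson
number, with mean $4\pi u\ell$, of independent geometric variables with mean
$(1-\ell/R)^{-1}$. Chernoff's bound gives
\begin{equation}\label{conc}
\bP_u\big(|n_x/(4\pi\ell)-u|>\ell^{-1/4}\big)\le e^{-c\sqrt\ell},
\qquad u\in[\tfrac18,8].
\end{equation}

\subsection{Comparison of the torus with interlacements}

Let $o=0$ and $o'$ be the two ends of the path on $\T_s$. Fix $k$, and let
$(\log s)^2\le\ell\le(\log s)^C$ and $\ell^3\le R\le s^{1/10}$. A quantity is
\emph{negligible} if it is $O(s^{-p})$ for every $p$, uniformly in the points
involved.

Cut the path into $m=\lfloor s^{1/2}\rfloor$ blocks of duration $\tau=s^3/m$.
The transition density at time $\tau$ is $s^{-3}(1+O(e^{-c\sqrt s}))$. So, up to
a density that differs negligibly from $1$, the terminal points of the blocks
are independent and uniform, and groups of blocks without a common end are
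independent. This remains true given $o'$. Call all blocks but the first and the
last \emph{inner}.

By the Green function bound on $\T_s$, a motion started outside $B(x_i,R)$ meets
$B(x_i,\ell)$ within time $2\tau$ with probability at most
\[
\eta=C\ell(R^{-1}+\tau s^{-3})=o(1).
\]
Lift an inner block to $\R^3$. The expected number of lifts of $B(x_i,\ell)$
that it meets is $s^{-3}$ times the expected volume of the Wiener sausage, which
is $4\pi\ell\tau+8\ell^2\sqrt{\pi\tau}+\frac43\pi\ell^3$ \cite{Sp}. After
meeting one lift, it meets on average $O(\ell\tau s^{-3})$ others. Hence an
inner block meets $B(x_i,\ell)$ with probability
\begin{equation}\label{hit}
h=(4\pi\ell/m)(1+O(s^{-c})).
\end{equation}

Let $n_i$ be the number of excursions at $x_i$ begun by time $s^3$. We claim
that, given $o'$ and up to negligible probability,
\begin{equation}\label{range}
\pi\ell\le n_i\le 15\pi\ell .
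\end{equation}
Indeed, the number of even inner blocks that meet $B(x_i,\ell)$ is binomial with
mean $(2+o(1))\pi\ell$, and the probability that some block stays in $B(x_i,R)$
is negligible. This gives the lower bound. Next, let $V$ count the visits of a
block to $B(x_i,\ell)$ that are separated by exits from $B(x_i,R)$. For an inner
block $\P(V\ge j)\le(1+o(1))h\eta^{j-1}$, so that $\E e^V\le1+2h$. By Chernoff's
bound the inner blocks of each parity contribute at most $6\pi\ell$. For the two
other blocks (reverse the last one) $\P(V\ge j)\le2\eta^{j-1}$, and each
contributes at most $\pi\ell$. This proves \eqref{range}.

\begin{lemma}\label{L3}
Let $R=\ell^3$ and condition on $o'$. Let $x_1,\dots,x_k$ have mutual distances
at least $2R$. Suppose that each $B(x_i,R)$ contains either no end of the path,
or just one, located at $x_i$. Then every event $F$ determined by the
configurations in the balls $B(x_i,\ell)$ satisfies
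\[
\P(F\mid o')\le s\sup_{u_1,\dots,u_k\in[1/4,4]}
(\bP_{u_1}\otimes\cdots\otimes\bP_{u_k})(F)+\text{a negligible term},
\]
with $\bP_{u_i}^*$ in place of $\bP_{u_i}$ when $x_i$ is an end.
\end{lemma}

\begin{proof}
Up to negligible probability, \eqref{range} holds and some inner block avoids
all the $B(x_i,R)$. Fix this block, for which there are at most $m$ choices. The
part before it and the reversed part after it are, up to a bounded density,
initial pieces of independent Brownian motions from $o$ and $o'$. The
configuration in $B(x_i,\ell)$ consists of the first $n_i'$ excursions of the
one and the first $n_i-n_i'$ excursions of the other, together with the initial
piece up to the exit from $B(x_i,R)$ if $x_i$ is an end. Fix these numbers, for
which there are at most $(C\ell)^{2k}$ choices, and apply Lemma \ref{L2} to the
two motions run forever. The initial pieces are $\cG$-measurable and
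independent, and the law of the trace of each is at most twice that of an
unstopped path. The total factor is at most $m(C\ell)^{3k}\le s$.
\end{proof}

\begin{lemma}\label{L4}
Let $R=s^{1/10}$, and let $o,x_1,\dots,x_k$ be non-random points at mutual
distances at least $2R$. Let $F_i$ be a function of the configuration in
$B(x_i,\ell)$ with values in $[0,s]$ and with
$\sup_{u\in[0,8]}\bE_uF_i\le\theta$, where $\theta\ge s^{-3}$. Let $\cA$ be the
event that $o'\notin\bigcup_iB(x_i,R)$. Then
\[
\E\Big(1_{\cA}\prod_iF_i\Big)=\prod_i\bE_1F_i+O(s^{-c}\theta^k).
\]
\end{lemma}

\begin{proof}
Except with probability $O(s^{-c})$, $n_i$ equals the number of inner blocks
that meet $B(x_i,\ell)$. The indicators of these meetings depend only on those
of the same or an adjacent block, and two such indicators both equal $1$ with
probability $O(h\eta+R^3s^{-3})$. The Chen--Stein bound \cite[Theorem 2]{AGG}
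gives a total variation error $O(m(h^2+h\eta+R^3s^{-3}))$ for their joint
Poisson approximation. By \eqref{hit}, $(n_i)$ is therefore within $O(s^{-c})$
of a vector $(n_i^\circ)$ of independent Poisson variables with mean $4\pi\ell$.

The $n_i$ are not $\cG$-measurable, since they depend on the durations of the
excursions. Run the path forever, and use a second clock that stops during
excursions. Let $\tilde n_i$ count the excursions at $x_i$ until this clock
shows $s^3$. Let $\mathcal B$ be the event that the path meets
$\bigcup_i\bar B(x_i,R)$ while this clock is in $[s^3-s,s^3]$. Both are
$\cG$-measurable. Up to negligible probability, \eqref{range} holds and the
first $16\pi\ell$ excursions at all the $x_i$ last at most $s$ in total. In that
case $\mathcal B^c$ implies $\cA$ and $n_i=\tilde n_i$, while $\mathcal B$
implies a visit to the large balls at a true time in $[s^3-s,s^3+s]$. Thus
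$\P(\mathcal B)\le CRs^{-2}$.

For $n\le16\pi\ell$, let $F_i^n$ be the value of $F_i$ on the first $n$
excursions at $x_i$, and let $f_i(n)$ be the mean of $F_i$ under
$\nu_{\ell,R}^n$. Put both equal to $0$ for larger $n$. By Lemma \ref{L2},
$f_i\le\ell\theta$. Up to a negligible term, the left-hand side in the lemma
differs from $\E\prod_iF_i^{\tilde n_i}$ by at most
\[
\E\Big(1_{\mathcal B}\prod_i\sum_nF_i^n\Big)\le\P(\mathcal B)(C\ell^2\theta)^k .
\]
Lemma \ref{L2} and the Poisson approximation give
\[
\E\prod_iF_i^{\tilde n_i}=(1+O(\ell^2/R))\,\E\prod_if_i(\tilde n_i)
=\prod_i\E f_i(n_i^\circ)+O(s^{-c}\theta^k).
\]
Under $\bP_1$ the number of excursions is $\cG$-measurable, is within
$O(\ell^2/R)$ of $n_i^\circ$ in total variation, and satisfies \eqref{conc}.
Hence also $\bE_1F_i=\E f_i(n_i^\circ)+O(s^{-c}\theta)$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T4}(a--b)}\label{S3}

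\subsection{Multiscale analysis}

Call $B(x,\ell)$ \emph{$(E,\mu)$-good} if every bounded $E$-solution in it
satisfies
\[
\sup_{B(x,1)}|\psi|\le e^{-\mu\ell}\sup_{B(x,\ell)}|\psi|,
\]
and \emph{$(E,\mu)$-bad} otherwise.

\begin{proposition}\label{P1}
There exist $L_0\in\N$, $E_1\in(0,\frac12)$ and $\mu>0$ such that, with
$L_{j+1}=L_j^5$, for all $j\ge0$ and $u,u'\in[\frac14,4]$,
\[
(\bP_u\otimes\bP_{u'})\big(\exists\,E\in[0,E_1]\colon
B_{L_j}\text{ is $(E,\mu)$-bad in both configurations}\big)
\le\exp(-L_j^{1/11}).
\]
\end{proposition}

We put $E_0=E_1/2$.

\begin{proof}
Let $U_0=[\frac18,8]$, and obtain $U_{j+1}$ by shortening $U_j$ by $L_j^{-1/4}$
at both ends. Let $\mu_0=c_0/L_0$ and $\mu_{j+1}=\mu_j(1-C_0/L_j)$, with $c_0$
small and $C_0$ large. For $L_0$ large, $U_j\supset[\frac14,4]$ and
$\mu_j\ge\mu:=\mu_0/2$. We prove the estimate by induction, with $\mu_j$ in
place of $\mu$ and for all $u,u'\in U_j$.

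\medskip\noindent
$\bullet$ \emph{Initial scale.} Let $L=L_0$. By scaling, a trajectory that meets
$B_L$ leaves a set of capacity at least $cL$ in $\bar B_{L/2}$ with probability
at least $c$. Except with probability $e^{-cL}$ some trajectory does so. Then a
Brownian motion from any point of $B_1$ hits $K$ before leaving $B_{3L/4}$ with
probability at least $c_1>0$. By the maximum principle, an $E$-solution
satisfies $\sup_{B_1}|\psi|\le(1-c_1+EL^2/6)\sup_{B_L}|\psi|$. Take
$E_1=c_1L_0^{-2}$.

\medskip\noindent
$\bullet$ \emph{Induction step.} Let $\ell=L_j$, $R=\ell^3$, $L=\ell^5$ and
$u,u'\in U_{j+1}$. Consider the balls $B(x,\ell)$ with $x\in\Z^3\cap B_L$. We
discard three events.

(i) In one of the configurations $n_x/(4\pi\ell)\notin U_j$ for some $x$. By
\eqref{conc}, this has probability at most $CL^3e^{-c\sqrt\ell}$.

(ii) Event (i) does not occur, and for some $E\le E_1$ one of the configurations
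has $2\ell$ balls that are $(E,\mu_j)$-bad, with centres at mutual distances at
least $2R$. Fix the centres, group them in pairs, and condition on $\cG$. By
Lemma \ref{L2} and the induction hypothesis, the pairs are independent, and each
is bad at a common energy with probability at most $\ell^2\exp(-\ell^{1/11})$.
So (ii) has probability at most
$2(CL^6\ell^2\exp(-\ell^{1/11}))^\ell\le e^{-\ell}$.

(iii) For some $E\le E_1$ the ball $B_L$ is $(E,e^{-\ell})$-resonant in both
configurations. By Lemma \ref{L1}, this has probability at most
$CL^{10}e^{-\ell}$.

The three probabilities add up to at most $\exp(-L^{1/11})$. Suppose that none
of the events occurs, fix $E\le E_1$, and take a configuration in which $B_L$ is
not resonant. We show that $B_L$ is $(E,\mu_{j+1})$-good in it.

The bad centres are covered by fewer than $2\ell$ balls $B(x,2R)$. Remove the
intervals $(|x|-3R,|x|+3R)$ from $[1,L-2\ell]$. There remain at most $2\ell$
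intervals $[a,b]$, at least $6R$ apart, of total length at least $L-C\ell^4$.
Let $\psi$ be a bounded $E$-solution in $B_L$, and put $M(r)=\sup_{B_r}|\psi|$
and $\mu'=\mu_j\ell/(\ell+1)$. If the lattice point nearest to $y$ is a good
centre, then
\begin{equation}\label{step}
|\psi(y)|\le e^{-\mu'(\ell+1)}\sup_{B(y,\ell+1)}|\psi|.
\end{equation}
Iterating this until we leave the shell $a\le|y|\le b$, we get in that shell
\[
|\psi(y)|\le\max\big\{e^{-\mu'(|y|-a)}M(a),\,e^{-\mu'(b-|y|)}M(b+2\ell)\big\}.
\]
If $b-a\ge R$, then we apply \eqref{nr} to $B_{a+R}\subset B_L$, which is not
resonant, to obtain
\[
M(a)\le e^{2\ell}\max\big\{e^{-\mu'(R-4)}M(a),\,e^{-\mu'(b-a-R)}M(b+2\ell)\big\}.
\]
Since $\mu'\ge c/\ell$, we have $\mu'(R-4)>2\ell$. Therefore
$M(a)\le e^{-\mu'(b-a-2R)}M(b+2\ell)$, which is also true when $b-a<R$.
Multiplying over the intervals, we find that
$M(1)\le e^{-\mu'(L-C\ell^4)}M(L)\le e^{-\mu_{j+1}L}M(L)$.
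\end{proof}

\subsection{Decay of solutions}

Put $\bar\mu=\mu/8$. Let $\Loc(D,\rho)$ be the event that for every
$E\in[0,E_1]$ there is a point $z$ such that all bounded $E$-solutions in $D$
satisfy
\[
|\psi(x)|\le\exp\big(-\bar\mu\,[d(x,\{z\}\cup D^c)-\rho]\big)\sup_D|\psi|,
\qquad x\in D.
\]

\begin{proposition}\label{P2}
\textup{(a)} $\bP_1(\Loc(B_L,\rho)^c)\le CL^6\exp(-\rho^{1/200})$ for all
$L,\rho\ge1$.\\
\textup{(b)} $\lim_{s\to\infty}\P\big(\Loc(\T_s,(\log s)^{960})\big)=1$.
\end{proposition}

\begin{proof}
(a) We may assume that $\rho$ is large. Let $\ell$ be the largest $L_j$ with
$4L_j^3\le\rho$, so that $4\ell^{15}>\rho$. By Proposition \ref{P1}, Lemma
\ref{L2} and \eqref{conc}, outside an event of the stated probability no two
points of $\Z^3\cap B_L$ at distance at least $2\ell^3$ are centres of bad
$\ell$-balls for a common $E$. For each $E$ the bad centres then lie within
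$2\ell^3$ of one point $z$. Iterate \eqref{step}.

(b) Let $\ell$ be the smallest $L_j\ge(\log s)^{12}$, so that
$\ell\le(\log s)^{60}$. Let $\mathcal X$ be a set of $O(s^3)$ points whose unit
balls cover $\T_s$. By Lemma \ref{L3}, Proposition \ref{P1} and Lemma \ref{L1},
the following hold with probability tending to $1$. First, $d(o,o')\ge s^{1/2}$.
Second, for each $E\le E_1$ there is a $z\in\mathcal X$ such that all centres in
$\mathcal X$ of bad $\ell$-balls lie within $2\ell^3$ of $\{z,o,o'\}$. Third,
for $L\in\{\ell^4,\ell^{16}\}$, no two points of $\mathcal X\cup\{o,o'\}$ that
satisfy the hypothesis of Lemma \ref{L3} at radius $L$ have $L$-balls that are
$(E,e^{-\ell})$-resonant for a common $E\le E_1$.

Fix $E$. If $d(z,\{o,o'\})\ge2\ell^{12}$, then take $L=\ell^4$ and
$Y=\{z,o,o'\}$. Otherwise take $L=\ell^{16}$ and $Y=\{o,o'\}$. All bad centres
lie within $L/10$ of $Y$, and there is a $y_1\in Y$ such that $B(y,L)$ is not
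resonant for $y\in Y\setminus\{y_1\}$. For such $y$, apply \eqref{nr} with
$r=L/2$ and iterate \eqref{step} on its right-hand side. This gives
$\sup_{B(y,L/3)}|\psi|\le e^{-\mu L/4}\sup_{B(y,L)}|\psi|$. Hence every
$x\notin B(y_1,L)$ satisfies $|\psi(x)|\le e^{-\bar\mu r}\sup_{B(x,r)}|\psi|$
with $r=\ell+1$ or $r=2L$. Iteration gives $\Loc(\T_s,\ell^{16})$, with $y_1$ as
the exceptional point.
\end{proof}

On the event in (b), a centre of an eigenfunction with eigenvalue at most $E_1$
lies within $(\log s)^{960}+C$ of the exceptional point. The eigenfunction is
bounded by \eqref{weyl}. Scaling back to $\T^3$ multiplies it by $s^{3/2}$, and
Theorem \ref{T1} follows with $A=961$ and $c=\bar\mu/2$.

\subsection{Infinite volume}

Distant balls are vacant with asymptotically independent probabilities. So there
are a.s.\ arbitrarily large vacant balls, and the spectrum is $[0,\infty)$ by
Weyl's criterion. Let $\Omega_\rho$ be the event that
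$\Loc(B_L,\rho+\log^{400}L)$ holds for all $L\in\N$. By Proposition \ref{P2}(a),
\begin{equation}\label{Om}
\bP_1(\Omega_\rho^c)\le C\exp(-\tfrac12\rho^{1/200}),
\end{equation}
and so a.s.\ $\Omega_\rho$ holds for some $\rho$.

We recall the generalised eigenfunction expansion. Let $w(x)=(1+|x|)^{-2}$. By
\eqref{weyl}, $w1_{[0,1]}(H)$ is a Hilbert--Schmidt operator. Hence, for
$f\in L^2$ with spectral measure $\sigma$, the vector measure $w1_{dE}(H)f$ on
$[0,1]$ has finite variation and a density $w\psi_E$ with respect to $\sigma$,
which is non-zero $\sigma$-a.e. For $\sigma$-a.e.\ $E$, the functions
$f_\eps=1_{[E\pm\eps]}(H)f/\sigma([E\pm\eps])$ satisfy $wf_\eps\to w\psi_E$ and
$w(H-E)f_\eps\to0$ in $L^2$. By Caccioppoli's inequality $\psi_E$ is an
$E$-solution in $\R^3$, and by the mean value inequality it is polynomially
bounded.

Let $\psi\ne0$ be such a solution, with $E\le E_1$. Evaluating the inequality in
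$\Loc(B_L,\rho+\log^{400}L)$ at a fixed point where $\psi\neq0$, we see that the
exceptional point is $o(L)$ as $L\to\infty$. Evaluating it at $|x|\approx L/2$,
we see that $\psi$ decays exponentially. So $E$ is an eigenvalue, which proves
Theorem \ref{T4}(a).

For Theorem \ref{T4}(b) take $x=0$ and $r=|y|$ large. The supremum is at most
$\sum_\vp\|\vp\|_{L^2(B_1)}\|\vp\|_{L^2(B(y,1))}$, with the sum over an
eigenbasis in $[0,E_0]$. This is always at most $C$. On $\Loc(B_{3r},r/10)$ each
term is at most $Ce^{-cr}\|\vp\|^2_{L^2(B_{3r+1})}$, so that the sum is at most
$Cr^3e^{-cr}$. Proposition \ref{P2}(a) completes the proof.

We record two consequences. Let $\vp$ be a normalised eigenfunction with
eigenvalue at most $E_1$ and centre $x_\vp$. On $\Omega_\rho$, apply $\Loc$ with
$L=\lceil4(|x|+|x_\vp|)\rceil$, first at $x_\vp$ and then at $x$. This gives
\begin{equation}\label{sule}
|\vp(x)|\le e^{-\bar\mu|x-x_\vp|/2}\qquad\text{if}\qquad
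|x-x_\vp|\ge C\big(\rho+\log^{400}(2+|x_\vp|)\big).
\end{equation}
By \eqref{weyl}, at most $C(L+\rho)^3$ orthonormal eigenfunctions of this kind
have their centres in $B_L$.

\begin{lemma}\label{L5}
$\bP_1$-a.s., every eigenvalue $\lambda<E_1$ has finite multiplicity $k$, and
$q(B_L,[\lambda\pm L^{-8}])\le k$ for all large $L$.
\end{lemma}

\begin{proof}
For $x\in\Z^3$ put $\ell=|x|^{1/4}$. By Lemmas \ref{L1}--\ref{L2} and
\eqref{conc}, the probability that $B_\ell$ and $B(x,\ell)$ are
$(E,|x|^{-7})$-resonant for a common $E\le1$ is $O(|x|^{-4})$. So a.s.\ this
happens for finitely many $x$ only. By \eqref{cut} and \eqref{sule}, $B_\ell$ is
$(\lambda,|x|^{-7})$-resonant for large $|x|$. So is $B(x,\ell)$, if there is an
eigenfunction with centre in $B(x,1)$ and eigenvalue within $\frac12|x|^{-7}$ of
$\lambda$. It follows that the multiplicity is finite, and that every member
$\vp$ of an eigenbasis with eigenvalue $\lambda'\in[0,E_1]\setminus\{\lambda\}$
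has $|\lambda'-\lambda|\ge c(1+|x_\vp|)^{-7}$, where $c>0$ is random.

Let $f$ be supported in $B_L$ and orthogonal to the eigenspace of $\lambda$. By
\eqref{sule}, its component along the $\vp$ with $|x_\vp|>2L$ has norm
$o(1)\|f\|$. Hence $\|(H-\lambda)f\|\ge cL^{-7}\|f\|$, which proves the claim.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

Define measures by $N_u(I)=|Q|^{-1}\bE_u\Tr(1_Q1_I(H))$, where the choice of the
cube or ball $Q$ is immaterial. Put $N=N_1$ and $N_u(E)=N_u([0,E])$.

\subsection{Convergence and positivity}

By the Feynman--Kac formula, the heat kernels of $H_D$ and $H_{B(x,\ell)}$ at
$(x,x;t)$ differ by $o(1)$ as $\ell\to\infty$, uniformly in $K$ and in
$D\supset B(x,\ell)$. Take $\ell=(\log s)^2$ and apply Lemma \ref{L4} with
$k=1,2$ and constant $\theta$. It shows that $s^{-3}\Tr e^{-tH}$ on $\T_s$
converges in mean square to $\int e^{-tE}N(dE)$ for each $t>0$. The continuity
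theorem for Laplace transforms gives (a).

In the same way, the measures $|Q|^{-1}\bE_u\Tr1_{dE}(H_Q)$ converge vaguely to
$N_u$ as the cube $Q$ increases to $\R^3$. Tiling by translates of a fixed cube
$Q$ and using \eqref{qtr} and superadditivity, we get
\begin{equation}\label{qN}
\bE_1\,q(Q,I)\le|Q|\,N(I)
\end{equation}
for every compact interval $I$. A large cube is vacant with positive
probability, so $N(E)>0$ for $E>0$. By domain monotonicity $N_u(E)$ is
non-increasing in $u$, and by scaling $N_u(E)=u^3N(E/u^2)$. Hence $E^{-3/2}N(E)$
is non-decreasing. This gives the inequality in (b), once $N$ is known to be
differentiable.

\subsection{Smoothness}

Let $f$ be smooth and supported in $(0,E_1)$. For large $\rho$, put
$B=B_{\rho/2}$, $H'=H_{B_\rho}$ and $\Pi=1_{[0,E_1]}(H')$. Let $\chi$ be a
cutoff that drops from $1$ to $0$ between the radii $3\rho/4$ and $3\rho/4+1$.
Computing the trace of $1_B(f(H)\chi-\chi f(H'))$ separately on the ranges of
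$\Pi$ and $1-\Pi$, we find that
\begin{align*}
\Tr(1_Bf(H))-\Tr(1_Bf(H'))
&=\sum_{\vp'}\big\langle1_B\vp',(f(H)-f(\lambda'))\chi\vp'\big\rangle\\
&\quad+\sum_{\vp}\big\langle(1-\Pi)1_B\vp,(f(\lambda)-f(H'))\chi\vp\big\rangle,
\end{align*}
where $(\lambda',\vp')$ and $(\lambda,\vp)$ run through the eigenpairs of $H'$
and $H$ in $[0,E_1]$. By \eqref{cut}, the term of an eigenfunction $\psi$ is at
most $C\|f'\|_\infty\|\psi\|_{L^2(B)}\|\psi\|_{L^2(U)}$. On
$\Loc(B_\rho,\rho/20)$ the product of the last two factors is at most
$e^{-c\rho}\sup_{B_\rho}\psi^2$. By \eqref{weyl} and Proposition \ref{P2}(a),
\begin{equation}\label{appr}
\Big|\int f\,dN-|B|^{-1}\bE_1\Tr(1_Bf(H'))\Big|\le C\|f\|_{C^1}\exp(-\rho^c).
\end{equation}
By \eqref{mix} and scaling, the second term on the left equals
\[
\rho^{-3}\sum_np_n(4\pi\rho)\int f(\lambda/\rho^2)\,\xi_n(d\lambda),
\]
where $\xi_n$ is the mean of
$|B_{1/2}|^{-1}\Tr(1_{B_{1/2}}1_{d\lambda}(H_{B_1}))$ under $\nu_1^n$. The
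measures $\xi_n$ do not depend on $\rho$, and $\xi_n([0,4L^2])\le CL^3$.

Take $f(E)=g(E)e^{itE}$ with $g\in C_c^\infty(0,E_1)$, put $L=|t|^{1/2}$, and
average over $\rho/L$ with a fixed smooth density supported in $(1,2)$. For
$\lambda$ in the relevant range, the phase $t\lambda/\rho^2$ has derivative of
order $|t|/L$. Also $\sum_n|p_n^{(j)}|\le2^j$. So $j$ integrations by parts in
$\rho$ bound the average by $C_j|t|^{-j/2}$. Together with \eqref{appr}, this
shows that the Fourier transform of $g\,dN$ decays faster than any power. Hence
$N$ is smooth on $(0,E_1)$.

\section{Proof of Theorem \ref{T4}(c)}\label{S5}

Suppose that the claim fails. By Lemma \ref{L5} and separability, there is an
orthogonal projection $\Pi_0$ of rank $k\ge2$, whose range consists of compactly
supported functions, such that the following event $\mathcal M$ has positive
probability: $H$ has an eigenvalue $\lambda\le E_0$ whose eigenprojection $\Pi$
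satisfies $\|\Pi-\Pi_0\|\le\frac1{10}$. We will show that $\lambda$ can be split
by an arbitrarily small amount at a bounded cost in probability, and that this
is impossible. Constants may now depend on $k$ and $\Pi_0$.

\subsection{Reduction to finite volume}

Let $\delta$ be small, and put
\[
L=(\log\delta)^2,\qquad g=\delta^{1/4},\qquad
\tilde H=H_{B_{2L}}+t1_{B_L^c},\quad t\in[0,1].
\]
A \emph{cluster} is a group of $k$ consecutive eigenvalues of $\tilde H$ in
$[0,E_1]$, at distance at least $g$ from the other eigenvalues, whose spectral
projection $P$ satisfies $\|P-\Pi_0\|\le\frac14$. There is at most one cluster,
because distinct commuting projections are at distance $1$. Its \emph{width} is
its diameter. We put $\Phi=(\sum_{i=1}^k\phi_i^2)^{1/2}$, where $(\phi_i)$ is an
orthonormal basis of the range of $P$.

Let $\cD$ be the event that there is a cluster with the better constants
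$\frac34E_1$, $2g$, $\frac15$ in place of $E_1$, $g$, $\frac14$, that its width
is at most $\delta$, and that $\Phi(x)\ge\delta^5$ for some $x$ with
$d(x,K)<\delta^2$. Let $\cD_a'$ be the event that there is a cluster with width
in $[\delta^a,\delta^{1/2}]$.

\begin{lemma}\label{L6}
\textup{(a)} For a suitable non-random $t=t(\delta)$,
$\liminf_{\delta\downarrow0}\bP_1(\cD)\ge\bP_1(\mathcal M)$.\\
\textup{(b)} For every $a\ge1$, $\lim_{\delta\downarrow0}\bP_1(\cD'_a)=0$,
uniformly in $t$.
\end{lemma}

\begin{proof}
(a) By Fubini's theorem it suffices to show that, for almost every configuration
in $\mathcal M$, the measure of the set of $t$ for which $\cD$ holds tends to
$1$. Label the eigenpairs of $\tilde H$ analytically in $t$. Then
$\lambda_i'(t)=\|\phi_i\|^2_{L^2(B_L^c)}\ge0$, and at most $CL^3$ branches meet
$[0,1]$. So, outside a set of $t$ of measure $CL^3g^{1/2}$, all branches with
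$\lambda_i(t)\in[\lambda\pm3g]$ have $\lambda_i'(t)\le g^{1/2}$. A unit vector
$f$ in the span of their eigenfunctions then has
$\|f\|_{L^2(B_L^c)}\le CL^{3/2}g^{1/4}$. For a cutoff $\chi$ that drops between
the radii $L+1$ and $L+2$, Caccioppoli's inequality gives
$\|(H-\lambda)\chi f\|\le\delta^{1/20}\|\chi f\|$. By Lemma \ref{L5}, there are
at most $k$ such branches.

Conversely, cutting off the range of $\Pi$ inside $B_L$, we obtain a
$k$-dimensional space on which $\|(\tilde H-\lambda)f\|\le e^{-cL}\|f\|$. So
there are exactly $k$ eigenvalues in $[\lambda\pm3g]$, they lie in
$[\lambda\pm e^{-cL}]$, and $\|P-\Pi\|$ is smaller than any power of $\delta$.

Let $\vp$ be a unit vector in the range of $\Pi$. The free Laplacian on $\R^3$
has no eigenvalues, so $\int\vp\,(\Delta+\lambda)f\ne0$ for some
$f\in C_c^\infty(\R^3)$. The integral is unchanged when $f$ is multiplied by a
smooth function that equals $1$ near $K$. Choose this function supported in the
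$\delta^2$-neighbourhood of $K$, with derivatives up to second order
$O(\delta^{-4})$. It follows that $\vp$, and hence $P\vp$, has norm at least
$c\delta^4$ on the part of that neighbourhood in the support of $f$, where $c>0$
depends on the configuration. Since $|P\vp|\le\Phi$, the event $\cD$ holds for
small $\delta$.

(b) Assume $\cD_a'$ and $\Loc(B_L,L/20)$. An eigenfunction $\phi_i$ of the
cluster is a solution in $B_L$ with $\|\Pi_0\phi_i\|\ge\frac34$. Hence it is
$O(e^{-cL})$ near $\partial B_{L/2}$. Cutting it off there and using \eqref{cut},
we see that the finite measure $\sigma(I)=\Tr(\Pi_01_I(H))$ gives mass at least
$\frac14$ to $[\lambda_i\pm\delta^a/3]$. Thus two disjoint intervals inside an
interval of length $2\delta^{1/2}$ both have mass at least $\frac14$. For a
fixed finite measure this is impossible once $\delta$ is small, since one of the
two misses the largest atom of the enclosing interval. As $\sigma$ depends on
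neither $\delta$ nor $t$, the claim follows.
\end{proof}

To reach a contradiction it remains to prove that, for some $a$ and all small
$\delta$,
\begin{equation}\label{goal}
\bP_1(\cD)\le C\,\bP_1(\cD_a').
\end{equation}

\subsection{Resampling a small piece of the path}

Let $r\in[\delta^2,\delta]$, and let $Z_r$ be the set of $z\in r\Z^3$ for which
$\bar B(z,r)$ meets $K$. For $z\in Z_r$, take the trajectory with the smallest
label that meets $\bar B(z,r)$, and its piece from the first entrance into this
ball, at $x_-$, to the next exit from $B(z,2r)$, at $x_+$. Let $\omega^z$ be
obtained from the configuration $\omega$ by resampling this piece independently,
given $x_-$ and $x_+$. Put $\omega^z=\omega$ if $z\notin Z_r$. By the strong
Markov property, $\omega^z$ has the law of $\omega$.

Fix $\omega\in\cD$ and $z\in Z_r$. Let $K_0$ be the closed union of all the
other pieces. For a compact null set $S\subset\bar B(z,2r)$, let $G_S$ be
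$(\tilde H+1)^{-1}$ for the obstacle $K_0\cup S$, and let $T_S=G_\emptyset-G_S$.
The strong Markov property at the hitting time of $S$ gives
\begin{equation}\label{TS}
|T_Sf(x)|\le\kappa(x)\sup_{B(z,2r)}|G_\emptyset f|,\qquad
\kappa(x)=1\wedge\frac{3r\,e^{-|x-z|}}{|x-z|}.
\end{equation}
Since $\|\kappa\|\le Cr$ and the $G_S$ are uniformly bounded from $L^2$ to
$L^\infty$, we have $\|T_S\|\le Cr$. Note that $r/g\le r^{3/4}$. Consequently
every obstacle $K_0\cup S$ has a cluster, of width at most $C\delta$, with
projection $P_S$ satisfying $\|P_S-P_\emptyset\|\le Cr^{3/4}$. Let $\Phi_S$ be
the corresponding function, and put $M_S(b)=\sup_{B(z,br)}\Phi_S$. For the
original piece we write $\Phi$ and $M^z(b)$.

\begin{lemma}\label{L7}
For all $S$,
\begin{equation}\label{comp}
\Phi_S\le2\Phi_\emptyset+C(\kappa+r^{3/4})M_\emptyset(2),\qquad
\Phi_\emptyset\le\Phi_S+C(\kappa+r^{3/4})M_\emptyset(2).
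\end{equation}
Moreover, there is a constant $b\ge4$ such that $M_\emptyset(b)\le2M_S(b)$ for
small $\delta$.
\end{lemma}

\begin{proof}
Let $G_\emptyset\phi_i=\theta_i\phi_i$, $i\le k$, be the cluster eigenpairs, and
let $\psi=(1-P_S)\phi_i$. Then $(G_S-\theta_i)\psi=-(1-P_S)T_S\phi_i$, so that
$\|\psi\|\le CrM_\emptyset(2)/g$ by \eqref{TS}. Rewriting the identity as
$\theta_i\psi=G_S\psi+T_S\phi_i-P_ST_S\phi_i$ and using the bounds from $L^2$ to
$L^\infty$, we get $|\psi|\le C(\kappa+r^{3/4})M_\emptyset(2)$. The $P_S\phi_i$
are a nearly orthonormal basis of the range of $P_S$, so
$(\sum_i(P_S\phi_i)^2)^{1/2}$ lies between $\frac12\Phi_S$ and $\Phi_S$. This
proves \eqref{comp}.

By Kato's inequality, $\Delta\Phi_\emptyset\ge-\Phi_\emptyset$ on $\R^3$. Hence
\begin{equation}\label{sub}
\Phi_\emptyset(x)+\tfrac16M_\emptyset(b)|x-z|^2
\quad\text{is subharmonic in }B(z,br).
\end{equation}
Near $\partial B(z,br)$, \eqref{comp} bounds this function by
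$M_S(b)+C(b^{-1}+r^{3/4}+b^2r^2)M_\emptyset(b)$. Take $b$ large and apply the
maximum principle.
\end{proof}

\begin{lemma}\label{L8}
For every $c_1>0$ there is a $c_2>0$ with the following property for small
$\delta$. If $M^z(2)\ge c_1M^z(b)$, then with probability at least $c_2$, given
$\omega$, the cluster of $\omega^z$ has width at least $c_2\,r\,M^z(b)^2$.
\end{lemma}

\begin{proof}
Put $w=M_\emptyset(b)$. By Lemma \ref{L7}, $w$ is comparable with $M^z(b)$, and
$M_\emptyset(2)\ge cw$. Let $(\phi_i)$ be as in the previous proof.

\medskip\noindent
$\bullet$ \emph{A small ball on which the eigenfunctions are nearly constant.}
Comparing the function in \eqref{sub} with a radial harmonic function, we get
$M_\emptyset(2)\le M_\emptyset(2-\gamma)+C(\gamma+r^2)w$. Fix $\gamma>0$ so
small that $M_\emptyset(2-\gamma)\ge cw$. The mean value inequality and
Caccioppoli's inequality give
\[
\int_{B(z,(2-\gamma/2)r)}\Phi_\emptyset^2\ge cr^3w^2,\qquad
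\sum_i\int_{B(z,3r)}|\nabla\phi_i|^2\le Crw^2 .
\]
Let $\eps<\gamma/20$ be a small constant, on which $c,C$ below do not depend.
Write $D_y=B(y,2\eps r)$ for $y\in B(z,(2-\gamma/4)r)$. Since
$\Phi_\emptyset\le w$ on these balls, the mean of $\Phi_\emptyset^2$ on $D_y$ is
at least $cw^2$ for a set of $y$ of volume at least $cr^3$. By Markov's
inequality we can choose such a $y$ with, in addition,
\begin{equation}\label{grad}
\sum_i\int_{D_y}|\nabla\phi_i|^2\le C\eps^3rw^2 .
\end{equation}
By Poincar\'e's inequality, some $\phi_i$ has mean on $D_y$ at least $cw$ in
absolute value.

\medskip\noindent
$\bullet$ \emph{Two types of pieces.} Let $\Gamma$ be the polygonal line from
$x_-$ via $y$ to $x_+$. Segments are polar. So there are $\eta=\eta(\eps)>0$ and
a Lipschitz function $\chi_1$ with values in $[0,1]$, supported in $B(z,3r)$ and
equal to $1$ within distance $2\eta r$ of $\Gamma$, such that
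$\|\nabla\chi_1\|^2\le\eps^3r$. Let $\Gamma'$ be the $\eta r$-neighbourhood of
$\Gamma$. Call $S$ \emph{thin} if $S\subset\Gamma'$. Call $S$ \emph{bulging} if
$S\subset\Gamma'\cup B(y,\eps r)$ and $\cp(S\cap\bar B(y,\eps r))\ge c\eps r$.

The resampled piece is of each type with probability bounded below, uniformly in
$r,x_\pm,y$. Indeed, scale to $r=1$. The piece is Brownian motion transformed by
the Poisson kernel at $x_+$. This kernel is bounded at distance $\eta$ from
$x_+$ and tends to infinity along $[y,x_+]$. So, from a small ball around a point
of $[y,x_+]$ close to $x_+$, the piece stays in $B(x_+,\eta)$ with probability
at least $\frac12$. A path that follows $\Gamma$ up to that ball stays in a
compact subset of $B(z,2)$, where the two laws are comparable and the support
theorem applies. Finally, a Brownian path from $B(y,\eps/4)$ to
$\partial B(y,\eps/2)$ has capacity at least $c\eps$ with probability at least
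$\frac12$.

\medskip\noindent
$\bullet$ \emph{A bulge is nearly of rank one.} Let $\mathcal E$ be the quadratic
form of $G_\emptyset^{-1}$. Let $f$ be a unit vector in the range of
$P_\emptyset$, and let $v=G_\emptyset f$. Then $G_Sf$ is the
$\mathcal E$-orthogonal projection of $v$ onto the form domain for $K_0\cup S$.
So, if $\chi$ is Lipschitz with values in $[0,1]$, is supported in $B(z,3r)$ and
equals $1$ near $S$, then
\begin{equation}\label{en}
\langle f,T_Sf\rangle=\mathcal E(T_Sf)\le\mathcal E(\chi v)
=\int|\nabla\chi|^2v^2+\int\chi^2vf
\le\int|\nabla\chi|^2v^2+Cr^3w^2 .
\end{equation}
For thin $S$ take $\chi=\chi_1$. Then all eigenvalues of the non-negative
$k\times k$ matrix $P_\emptyset T_SP_\emptyset$ are at most $C\eps^3rw^2$.

For bulging $S$ take $\chi=\chi_1\vee\chi_2$, where $\chi_2$ is supported in
$D_y$, equals $1$ near $\bar B(y,\eps r)$, and has gradient at most
$C/(\eps r)$. Since $k\ge2$, we can choose $f$ such that the mean $\bar v$ of
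$v$ on $D_y$ is zero. By \eqref{grad}, \eqref{en} and Poincar\'e's inequality,
the smallest eigenvalue of $P_\emptyset T_SP_\emptyset$ is at most
$C\eps^3rw^2$. Next choose $f=\phi_i$ with $|\bar v|\ge cw$. The function
$T_Sf-\chi_2(v-\bar v)$ equals $\bar v$ quasi-everywhere on
$S\cap\bar B(y,\eps r)$. By the variational definition of capacity,
\[
|\bar v|\,(c\eps r)^{1/2}\le\|\nabla T_Sf\|+\|\nabla(\chi_2(v-\bar v))\|
\le\langle f,T_Sf\rangle^{1/2}+C(\eps^3r)^{1/2}w .
\]
For small $\eps$, the largest eigenvalue is therefore at least $c\eps rw^2$.

\medskip\noindent
$\bullet$ \emph{Conclusion.} The diameter of the spectrum is a seminorm on
symmetric matrices. By the above, it is at least $c\eps rw^2$ for the difference
of the matrices $P_\emptyset G_SP_\emptyset$ of any thin and any bulging piece.
So the spectrum of $P_\emptyset G_SP_\emptyset$ has diameter at least
$\frac12c\eps rw^2$ either for all thin $S$ or for all bulging $S$.

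If the diagonal blocks of a symmetric operator have spectra at distance $d$, and
the off-diagonal block has norm $e$, then removing the latter moves the ordered
eigenvalues by at most $e^2/d$ (see \cite{Ma}; the case of compact non-negative
operators follows by approximation). For $G_S$, decomposed along $P_\emptyset$,
we have $d\ge cg$ and $e\le\|T_SP_\emptyset\|\le Crw$. The error is thus at most
$Cr^{7/4}w^2=o(rw^2)$. Passing from $G_S$ to its inverse does not decrease the
width.
\end{proof}

\subsection{Choice of the piece}

We first choose the scale. Put $W(r)=\sum_{z\in Z_r}M^z(2)^6$ and $b'=b+4$. For
$z\in Z_r$, the ball $B(z,(b+3)r)$ is contained in $B(z',2b'r)$ for some
$z'\in Z_{b'r}$, and each $z'$ serves a bounded number of $z$. Hence
\begin{equation}\label{W}
W(r)\le\sum_{z\in Z_r}M^z(b+3)^6\le CW(b'r).
\end{equation}
On $\cD$ we have $W(\delta^2)\ge\delta^{30}$ and $W(r)\le C(L/r)^3$. There are
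of order $\log(1/\delta)$ scales $r=\delta^2(b')^i\le\delta$. By \eqref{W},
$W(r)\ge\delta^C$ at all of them, and the numbers $\log(CW(b'r)/W(r))$ are
non-negative. These numbers telescope, so their average is bounded. Thus
$W(b'r)\le C_1W(r)$ for at least half of the scales. Consequently there is a
non-random scale $r$ such that
\[
\cD_r=\cD\cap\{W(b'r)\le C_1W(r)\}
\quad\text{satisfies}\quad\bP_1(\cD_r)\ge\tfrac12\bP_1(\cD).
\]

We next choose the place. For a configuration with a cluster, put
\[
\Sigma=\sum_{z\in Z_r}M^z(b)^6,\qquad
\alpha_z=1_{\{z\in Z_r\}}M^z(b)^6/\Sigma .
\]
Put $\alpha_z=0$ if there is no cluster or $\Sigma=0$. Then $\sum_z\alpha_z\le1$
always. On $\cD_r$ we have $W(r)\le\Sigma\le CW(r)$. Call $z\in Z_r$
\emph{regular} if $M^z(2)\ge c_1M^z(b)$ and $M^z(b)\ge\delta^{C_2}$. For $c_1$
small and $C_2$ large, the other $z$ contribute at most half of $W(r)$. So on
$\cD_r$ the regular $z$ have total weight at least $c$.

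Let $\omega\in\cD_r$ and let $z$ be regular. We claim that
\begin{equation}\label{al}
\alpha_z(\omega^z)\ge c\,\alpha_z(\omega).
\end{equation}
By Lemma \ref{L7}, resampling changes $M^z(b)$ by a bounded factor, and the new
function $\Phi$ is at most $2\Phi+C(\kappa+r^{3/4})M^z(b)$. So the new value of
$M^{z'}(b)$ is at most
\[
2M^{z'}(b)+C\big((1\wedge r/|z-z'|)+r^{3/4}\big)M^z(b).
\]
Only $O((L/r)^3)$ points $z'$ contribute, and the sum over them of the sixth
power of the bracket is bounded. The points that join $Z_r$ lie within $3r$ of
$z$, and contribute at most $CM^z(b+3)^6\le C\Sigma$ by \eqref{W}. Thus
$\Sigma(\omega^z)\le C\Sigma(\omega)$, which proves \eqref{al}.

By Lemma \ref{L8}, $\omega^z\in\cD_a'$ with conditional probability at least
$c_2$, where $a=2C_2+3$. Since $\omega^z$ has the law of $\omega$,
\[
c\,\bP_1(\cD_r)\le\sum_z\bE_1\big(\alpha_z(\omega^z)1_{\cD_a'}(\omega^z)\big)
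=\sum_z\bE_1\big(\alpha_z1_{\cD_a'}\big)\le\bP_1(\cD_a').
\]
This is \eqref{goal}, and Theorem \ref{T4}(c) follows.

\section{Proof of Theorem \ref{T3}}\label{S6}

\subsection{One cube}

For $m\in\N$, define a measure on $[0,E_0]$ by
\[
N^{(m)}(I)=\bE_1\sum_{\lambda\in I}\|\vp_\lambda\|^2_{L^2([0,1]^3)}\,
1\big\{q(B_L,[\lambda\pm L^{-8}])\ge2\text{ for some }L\ge m\big\},
\]
where the sum is over the eigenvalues of $H$. By Theorem \ref{T4}(c), Lemma
\ref{L5} and dominated convergence, $N^{(m)}\downarrow0$. Hence, for almost
every $E\in(0,E_0)$, all the $N^{(m)}$ have a derivative at $E$, and these
derivatives tend to $0$. Fix such an $E$.

Let $\rho=(\log s)^{1000}$, and partition $\T_s$ into equal cubes $Q$ with
midpoints $x_Q$ and side $L\in[\rho^4,2\rho^4]$. Let $Q^\pm$ be the concentric
cubes with side $L\pm8\rho^3$. Let $J_1,\dots,J_p$ be compact intervals with
disjoint non-empty interiors. Put $I_i=E+s^{-3}J_i$, and let $I_i^\pm$ be $I_i$
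lengthened or shortened by $s^{-4}$ at both ends. Define
\[
Y_{Q,i}=1\big\{q(B(x,\rho),I_i)\ge1\text{ for some }
x\in Q^-\cap(x_Q+\Z^3)\big\},\qquad Z_{Q,i}=q(Q^+,I_i^+).
\]
These are functions of the configuration in $B(x_Q,2L)$, and
$Y_{Q,i}\le Z_{Q,i}\le CL^3$. By Lemma \ref{L1}, they satisfy the hypothesis of
Lemma \ref{L4} with $\theta=s^{-3+o(1)}$.

\begin{lemma}\label{L9}
For every non-empty $\mathcal S\subset\{1,\dots,p\}$, both
$\bE_1\max_{i\in\mathcal S}Y_{Q,i}$ and $\bE_1\sum_{i\in\mathcal S}Z_{Q,i}$
equal
\[
(1+o(1))\,N'(E)\,s^{-3}|Q|\sum_{i\in\mathcal S}|J_i|.
\]
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{qN} and Theorem \ref{T2}(b). For the lower
bound take $x_Q=0$, let $Q'$ be the concentric cube with side $L-10\rho^3$, and
put
\[
\mathcal T=\sum_{i\in\mathcal S}\sum_{\lambda\in I_i^-}
\|\vp_\lambda\|^2_{L^2(Q')}.
\]
Then $\bE_1\mathcal T=|Q'|\sum_{i\in\mathcal S}N(I_i^-)$ has the stated
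asymptotics. We have $\mathcal T\le CL^3$, so by \eqref{Om} we may restrict to
the event $\Omega_{(\log s)^{400}}$. By \eqref{sule}, the eigenfunctions with
centre farther than $\rho$ from $Q'$ contribute negligibly to $\mathcal T$.

Each remaining eigenfunction in the sum forces
$\max_{i\in\mathcal S}Y_{Q,i}=1$, by \eqref{cut}. If there is just one, then it
contributes at most $1$. If there are at least two, then cutting them off shows
that $q(B(x,3L),[\lambda\pm(3L)^{-8}])\ge2$ for each of their eigenvalues
$\lambda$ and all $x\in Q$. Covering $Q'$ by unit cubes and using translation
invariance, we get, for fixed $m$ and up to a negligible term,
\[
\bE_1\mathcal T\le\bE_1\max_{i\in\mathcal S}Y_{Q,i}
+C|Q|\,N^{(m)}([E\pm Cs^{-3}]).
\]
Divide by $s^{-3}|Q|$, and let first $s\to\infty$ and then $m\to\infty$.
\end{proof}

\subsection{Poisson convergence}

On the torus, set $Y_{Q,i}$ and $Z_{Q,i}$ to $0$ if $d(x_Q,o)<2s^{1/10}$ or
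$d(x_Q,o')<s^{1/10}$. Let $X_{Q,i}$ be the number of eigenfunctions with
eigenvalue in $I_i$ and centre in $Q$. We claim that, with probability tending
to $1$,
\begin{equation}\label{XY}
X_{Q,i}=Y_{Q,i}\qquad\text{for all }Q\text{ and }i.
\end{equation}
Assume the conclusion of Theorem \ref{T1}, and that $d(o,o')\ge s^{1/2}$.
Consider an eigenfunction with eigenvalue in $I_i$ and centre within
$3s^{1/10}$ of an end. It makes one of the following balls
$(E,Cs^{-3})$-resonant: $B(o,\rho^4)$, $B(o',\rho^4)$, or one of $O(s^{3/10})$
balls $B(x,\rho)$ with $d(x,\{o,o'\})\ge\rho^3$. By Lemmas \ref{L1} and
\ref{L3}, each has probability at most $s^{-2+o(1)}$ of being so. Hence we may
assume that there is no such eigenfunction. Cutting off the eigenfunctions with
centre in $Q$, we then get $X_{Q,i}\le Z_{Q,i}$ for all $Q$.

On the other hand, $\sum_QY_{Q,i}\le q(\T_s,I_i)\le\sum_QX_{Q,i}$. Finally,
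$\E\sum_Q(Z_{Q,i}-Y_{Q,i})\to0$ by Lemmas \ref{L4} and \ref{L9}, so that
$Y_{Q,i}=Z_{Q,i}$ for all $Q$ with probability tending to $1$. Together these
prove \eqref{XY}.

Every finite union of boxes in $\R\times\T^3$ has, up to boundaries, the form
$\Lambda=\bigcup_iJ_i\times A_i$, where each $A_i$ is a finite union of boxes.
Put $Y_Q=\max\{Y_{Q,i}\colon x_Q/s\in A_i\}$, with $\max\emptyset=0$. By Lemmas
\ref{L4} and \ref{L9}, the cubes that meet the boundary of some $sA_i$
contribute $o(1)$ in mean, and so does the difference between the sum and the
maximum over $i$. By \eqref{XY}, therefore, $\Xi_s(\Lambda)=\sum_QY_Q$ with
probability tending to $1$.

The $k$-th factorial moment of $\sum_QY_Q$ is the sum of
$\E(Y_{Q_1}\cdots Y_{Q_k})$ over $k$-tuples of distinct cubes. By Lemmas
\ref{L4} and \ref{L9}, the tuples whose midpoints have mutual distances at least
$2s^{1/10}$ contribute $(N'(E)|\Lambda|)^k+o(1)$. There are $O(s^{3k-27/10})$
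other tuples. For each of these, sum over the positions of the $k$ resonant
balls of radius $\rho$. Their centres are at least $8\rho^3$ apart and far from
$o$ and $o'$. Lemmas \ref{L1} and \ref{L3} give
$\E(Y_{Q_1}\cdots Y_{Q_k})\le s^{1-3k+o(1)}$, so that these tuples contribute
$o(1)$.

Hence $\Xi_s(\Lambda)$ converges to a Poisson variable with mean
$N'(E)|\Lambda|$ for every finite union of boxes $\Lambda$. Since the Poisson
process is simple, this implies convergence of the point processes
\cite[Chapter 16]{Ka}, and proves Theorem \ref{T3}.

\begin{thebibliography}{99}\small

\bibitem{AGG} R.\ Arratia, L.\ Goldstein and L.\ Gordon, Two moments suffice for
Poisson approximations: the Chen--Stein method, Ann.\ Probab.\ 17 (1989) 9--25.

\bibitem{BBH1} M.\ van den Berg, E.\ Bolthausen and F.\ den Hollander, Heat
content and inradius for regions with a Brownian boundary, arXiv:1304.0579.

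\bibitem{BBH2} M.\ van den Berg, E.\ Bolthausen and F.\ den Hollander, Torsional
rigidity for regions with a Brownian boundary, arXiv:1604.07007.

\bibitem{BK} J.\ Bourgain and C.\ Kenig, On localization in the continuous
Anderson--Bernoulli model in higher dimension, Invent.\ Math.\ 161 (2005)
389--426.

\bibitem{Ch} V.\ Chulaevsky, Direct scaling analysis of localization in
disordered systems I, arXiv:1102.5059.

\bibitem{DPR} A.\ Dembo, Y.\ Peres and J.\ Rosen, Brownian motion on compact
manifolds: cover time and late points, Electron.\ J.\ Probab.\ 8 (2003), no.\ 15.

\bibitem{DE} A.\ Dietlein and A.\ Elgart, Level spacing and Poisson statistics
for continuum random Schr\"odinger operators, arXiv:1712.03925.

\bibitem{DK} H.\ von Dreifus and A.\ Klein, A new proof of localization in the
Anderson tight binding model, Commun.\ Math.\ Phys.\ 124 (1989) 285--299.

\bibitem{FS} J.\ Fr\"ohlich and T.\ Spencer, Absence of diffusion in the Anderson
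tight binding model for large disorder or low energy, Commun.\ Math.\ Phys.\ 88
(1983) 151--184.

\bibitem{GHK} F.\ Germinet, P.D.\ Hislop and A.\ Klein, Localization for
Schr\"odinger operators with Poisson random potential, J.\ Eur.\ Math.\ Soc.\ 9
(2007) 577--607.

\bibitem{GK} F.\ Germinet and F.\ Klopp, Spectral statistics for random
Schr\"odinger operators in the localized regime, arXiv:1011.1832.

\bibitem{GdH} J.\ Goodman and F.\ den Hollander, Extremal geometry of a Brownian
porous medium, arXiv:1211.3630.

\bibitem{Ka} O.\ Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed.,
Springer, 2002.

\bibitem{Ma} R.\ Mathias, Quadratic residual bounds for the Hermitian eigenvalue
problem, SIAM J.\ Matrix Anal.\ Appl.\ 19 (1998) 541--550.

\bibitem{Mi} N.\ Minami, Local fluctuation of the spectrum of a multidimensional
Anderson tight binding model, Commun.\ Math.\ Phys.\ 177 (1996) 709--725.

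\bibitem{Mo} S.A.\ Molchanov, The local structure of the spectrum of the
one-dimensional Schr\"odinger operator, Commun.\ Math.\ Phys.\ 78 (1981)
429--446.

\bibitem{Si} B.\ Simon, Cyclic vectors in the Anderson model, Rev.\ Math.\
Phys.\ 6 (1994) 1183--1185.

\bibitem{Sp} F.\ Spitzer, Electrostatic capacity, heat flow, and Brownian motion,
Z.\ Wahrsch.\ Verw.\ Gebiete 3 (1964) 110--121.

\bibitem{Sz1} A.-S.\ Sznitman, Vacant set of random interlacements and
percolation, Ann.\ Math.\ 171 (2010) 2039--2087.

\bibitem{Sz2} A.-S.\ Sznitman, On scaling limits and Brownian interlacements,
arXiv:1209.4531.

\bibitem{Ti} A.\ Tip, Absolute continuity of the integrated density of states of
the quantum Lorentz gas for a class of repulsive potentials, J.\ Phys.\ A 27
(1994) 1057--1069.

\end{thebibliography}
\end{document}
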